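\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\ensuremath{\mathrm{W}[1]}}

\begin{document}

\title{Parameterized Inapproximability of the Minimum Distance Problem for Left Regular LDPC Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The minimum distance problem (MDP) asks whether a parity-check matrix has a nonzero codeword of weight at most $w$. It is \W-hard with parameter $w$, but the known reductions do not bound the column weight. For low-density parity-check (LDPC) codes of fixed column weight, parameterized hardness has been established only for the exact-weight and inhomogeneous variants. We prove that the MDP itself is \W-complete on $J$-left regular Tanner graphs for every fixed $J\geq3$, and that it has no fixed-parameter approximation of any ratio unless $\mathrm{FPT}=\W$. More precisely, for every computable function $g$, it is \W-hard under deterministic reductions to distinguish graphs with a codeword of weight $w$ from graphs with no stopping set of size at most $g(w)$. This holds under any fixed lower bound on the girth and over all fields simultaneously. Under randomized reductions the gap grows to $N^{\varepsilon(w)}$, where $N$ is the block length and $\varepsilon$ is any computable function tending to zero. The proof encodes cliques by bivariate polynomials, shows that in a no-instance every stopping set is determined by a very small fraction of its nodes, and removes the small sets of this kind with an algebraic coloring.
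\end{abstract}

\begin{IEEEkeywords}
Left regular LDPC codes, minimum distance, stopping sets, even covers, W[1]-completeness, parameterized inapproximability.
\end{IEEEkeywords}

\section{Introduction}\label{sec:intro}

\IEEEPARstart{T}{he} error floor of a low-density parity-check (LDPC) code \cite{Gallager} is governed by small configurations in its Tanner graph. Light codewords cause errors under every decoder, and small stopping sets halt iterative erasure decoding \cite{Di}. A code designer therefore wants to know whether such a configuration of size at most $w$ exists, usually for $w$ far below the block length $N$. Exhaustive search takes time $N^{O(w)}$. The natural question is whether sparse columns permit a running time of $f(w)N^{O(1)}$, at least for an approximate answer.

This \emph{minimum distance problem} (MDP), also called \textsc{Even Set}, can be phrased in terms of hypergraphs. The columns of a binary matrix of column weight $J$ are the hyperedges of a $J$-uniform hypergraph. A codeword is an \emph{even cover}, that is, a family of hyperedges meeting every vertex an even number of times. For $J=2$ the task is to find a shortest cycle in a graph, which is easy. The first unresolved case is $J=3$.

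For unrestricted matrices much is known. The MDP is NP-complete \cite{Vardy} and hard to approximate \cite{DMS}, and Hair and Sahai \cite{HS} recently proved NP-hardness within $N^{1-\epsilon}$. Stopping sets are also NP-hard to approximate \cite{MM}. The parameterized complexity of the MDP was raised by Downey et al.\ \cite{DFVW} and stayed open for two decades, until Bhattacharyya et al.\ \cite{BBE} proved \W-hardness for every constant approximation factor under randomized reductions. Bennett et al.\ \cite{BCGR} extended this to all fixed finite fields, and Hirahara et al.\ \cite{HLLO} obtained deterministic reductions; see \cite[Sec.~1.1]{HS} for related work. These reductions use BCH codes and give no bound on the column weight in terms of $w$. Splitting the columns into pieces of weight three would therefore make the parameter depend on $N$. For column weight three, Arvind et al.\ \cite{AKKT} proved \W-hardness of the inhomogeneous problem and of finding a codeword of weight \emph{exactly} $w$. Jia et al.\ \cite{Jia} proved that the exact-weight problem is \W-complete for every fixed $J\geq3$, and that the MDP is NP-complete for left regular and biregular graphs. Exact-weight instances may contain lighter codewords, so these results leave the parameterized complexity of the minimum distance undecided.

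This paper settles that question, together with its approximate version. For every fixed $J\geq3$, the MDP is \W-complete on $J$-left regular Tanner graphs, even when the girth exceeds any prescribed constant. Moreover, for every computable $g$, a deterministic reduction from \textsc{Clique} produces a graph that has a codeword of weight $w$ in the yes-case and no stopping set of size at most $g(w)$ in the no-case (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}). A randomized version gives the factor $N^{\varepsilon(w)}$ for every computable $\varepsilon(w)\to0$ (Theorem~\ref{thm:random}).

Thus the constant-factor theorems of \cite{BBE,BCGR,HLLO} are strengthened in two directions at once: the factor becomes arbitrary, and the matrix has only three nonzero entries per column. Since the no-case concerns stopping sets, it depends only on the positions of those entries. The same instances are consequently hard over every field, for the shortest vector problem, and for finding a smallest $2$-cycle in a simplicial complex (Corollary~\ref{cor:other}).

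\section{Overview}\label{sec:overview}

The main difficulty is that a homogeneous system has no target vector to force a solution through the whole construction. Any gadget may contain a light codeword of its own, and linear gadgets of bounded column weight typically do. The reduction deals with this in three steps:
\[
(G,k)\ \xrightarrow{\ \text{polynomial encoding}\ }\ \G_0\
\xrightarrow{\ \text{coloring}\ }\ \G_h\
\xrightarrow{\ \text{degree reduction}\ }\ H .
\]

First, Section~\ref{sec:base} builds a Tanner graph $\G_0$ whose left degree $B$ depends only on $k$. A $k$-tuple of vertices of $G$ is viewed as a bivariate polynomial. Variable nodes describe its restrictions to the $2B$ lines of a $B\times B$ grid, and checks compare these restrictions at grid points. A clique gives a codeword of weight $2B$. Tables of this kind are familiar from low-degree testing \cite{PS} and from lattice and coding reductions \cite{DKRS,HS}.

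The graph $\G_0$ also has unwanted stopping sets. For example, when $k\geq4$ one can fix a line and choose, for each of its $B$ points, a modification of a node that is invisible at that point. The subset sums of these modifications give a stopping set with at most $2^B$ nodes. This set is large, but it has very few degrees of freedom. Our main structural result, Lemma~\ref{lem:generate}, says that if $G$ has no $k$-clique, then \emph{every} stopping set behaves in this way: it can be recovered by interpolation from a $1/(8kB)$ fraction of its nodes. The argument is a form of bootstrap percolation; compare the contagious sets in expanders studied in \cite{CFKR}.

Second, Section~\ref{sec:left} colors the nodes and requires all selected nodes on the same line to have the same color. A clique uses one node per line, so it always meets this requirement, and there are only polynomially many color choices to enumerate. In a no-instance, a stopping set would have to satisfy more color equations than it has degrees of freedom. For a suitably generic coloring this is impossible up to any prescribed size. Creating a gap by such a threshold is in the spirit of Lin's reduction for \textsc{Biclique} \cite{Lin}.

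Third, each variable node is replaced by a fixed high-girth gadget, which lowers the left degree to $J$. Section~\ref{sec:inter} prepares this gadget and the two algebraic tools used above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Tanner Graphs and Stopping Sets}

A \emph{Tanner graph} $\G=(L,R,E)$ is a simple bipartite graph with variable nodes $L$ and check nodes $R$. We shorten these names to \emph{nodes} and \emph{checks}. The graph is \emph{$J$-left regular} if every node has exactly $J$ checks. The Tanner graph of a matrix joins a column to a row when the corresponding entry is nonzero. We write $d(\G)$ for the minimum distance of the binary code defined by $\G$.

\begin{definition}[Covered checks and stopping sets]
Let $v$ be a node and $Z$ a set of nodes. A check of $v$ is \emph{covered by $Z$} if it is adjacent to a node of $Z\setminus\{v\}$. A nonempty set $S\subseteq L$ is a \emph{stopping set} if every check of every $v\in S$ is covered by $S$. The \emph{stopping distance} $s(\G)$ is the least size of a stopping set.
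\end{definition}

A minimum over an empty family is $\infty$.

\begin{proposition}\label{prop:support}
Let $H$ be a matrix over a field or over $\mathbb Z$, with Tanner graph $\G$. The support of every nonzero vector in $\ker H$ is a stopping set. In particular, $s(\G)\leq d(\G)$.
\end{proposition}

\begin{proof}
A row that meets the support in exactly one coordinate has nonzero inner product with the vector.
\end{proof}

\subsection{Complexity-Theoretic Background}

An \emph{FPT algorithm} runs in time $f(k)n^{O(1)}$, where $n$ is the input size, $k$ is the parameter, and $f$ is computable. An \emph{FPT reduction} is a many-one reduction with this running time whose output parameter is bounded by a computable function of $k$. We use two standard \W-complete problems \cite{FG}. One is \textsc{Clique}, which asks whether a simple graph has $k$ pairwise adjacent vertices. The other asks whether a given nondeterministic single-tape Turing machine accepts the empty input within $k$ steps.

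\subsection{Problem Formulations}

Each of the following problems takes a $J$-left regular Tanner graph $\G$ and an integer parameter $w$.
\begin{itemize}
\item $\textsc{MinDistance}_J$: decide whether $d(\G)\leq w$.
\item $\textsc{MinStop}_J$: decide whether $s(\G)\leq w$.
\item $\textsc{Gap}_{J,g}$, for a computable $g$ with $g(w)\geq w$: distinguish $d(\G)\leq w$ from $s(\G)>g(w)$.
\end{itemize}
By Proposition~\ref{prop:support}, an FPT algorithm that approximates either $d(\G)$ or $s(\G)$ within a factor $g(w)/w$ solves $\textsc{Gap}_{J,g}$.

\section{Intermediate Constructions}\label{sec:inter}

The three constructions in this section do not depend on the input graph.

\subsection{Rigid Evaluation Points}

We first choose evaluation points at which distinct low-degree polynomials cannot have a dense pattern of agreements. The use of generic parameters and spanning subgraphs for this purpose follows an idea from discrete tomography \cite{MPS}.

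\begin{lemma}\label{lem:rigid}
Given $k,B\geq2$, one can compute a prime $p>2B$ and a set $\X\subseteq\F_p$ of size $B$ with the following property. Let $P_a,P'_b$, for $a,b\in\mathbb Z_{2k}$, be polynomials of degree less than $k$ with coefficients in an $\F_p$-vector space. If $P_a(t_{ab})=P'_b(t_{ab})$ for $4k^2$ pairwise distinct points $t_{ab}\in\X$, then all $4k$ polynomials are equal.
\end{lemma}

\begin{proof}
Choose a prime $p>2B+B^2+4k^3B^{4k^2}$. By applying linear functionals, it suffices to treat coefficients in $\F_p$. Regard the equations $P_a(Y_{ab})=P'_b(Y_{ab})$ as a linear system in the $4k^2$ coefficients, with indeterminates $Y_{ab}$. Under any substitution, the tuples of equal polynomials form a $k$-dimensional space of solutions.

For $0\leq i<k$, substitute $Y_{ab}=i$ whenever $b-a\in\{2i,2i+1\}$. For each $i$, these pairs form a Hamilton cycle of $K_{2k,2k}$, so all the polynomials agree at $i$. They agree at $k$ points and hence are equal. The system thus has rank $4k^2-k$ under this substitution. Consequently, some minor $\Delta(Y)$ of that order is a nonzero polynomial, of degree at most $4k^3$.

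Consider
\[
\prod_{i<j}(X_i-X_j)\ \prod_{\iota}\Delta\bigl((X_{\iota(a,b)})_{a,b}\bigr),
\]
where $\iota$ ranges over the injections $\mathbb Z_{2k}^2\to\{1,\ldots,B\}$. This polynomial is nonzero and has degree less than $p$. Exhaustive search therefore finds a point of $\F_p^B$ at which it does not vanish. Let $\X$ consist of the coordinates of that point. Every injective substitution from $\X$ gives rank $4k^2-k$, as required.
\end{proof}

\subsection{Evasive Colorings}

The next lemma gives a coloring under which a set of points with few degrees of freedom must use many colors. It is related to subspace evasive sets \cite{DL}, in particular to their construction from random polynomials \cite{ST}. To make the coefficients explicit, we use the familiar dimension count for annihilating polynomials, as in \cite{KV}.

\begin{lemma}\label{lem:evasive}
Given $\nu,D\geq1$, one can compute $m_0$ with the following property. For every prime $p$ and every $q=p^m$ with $m\geq m_0$, one can construct a map $h:\F_q^\nu\to\F_q$ in time $f(\nu,D)q^{O(\nu)}$, with $f$ computable, for which the following holds.

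Let $s\leq D$, let $A_1,\ldots,A_s:\F_q^\lambda\to\F_q^\nu$ be affine maps with coefficients in $\F_p$, and let $z\in\F_q^\lambda$. If the points $A_1(z),\ldots,A_s(z)$ are distinct and $h$ takes at most $\beta$ values on them, then
\[
s\leq\lambda+\beta .
\]
\end{lemma}

\begin{proof}
List the monomials of total degree less than $D$ in $\nu$ variables as $\chi_1,\ldots,\chi_\mu$. Put
\[
\Lambda=(2D^2\mu)^\mu,\qquad m_0=\Lambda^\mu .
\]
Write $\F_q=\F_p(\omega)$, finding an irreducible polynomial by exhaustive search, and define
\[
h=\sum_{i=1}^{\mu}\theta_i\chi_i,\qquad \theta_i=\omega^{\Lambda^{i-1}} .
\]
For $\alpha\in\{0,\ldots,\Lambda-1\}^\mu$, the products $\theta^\alpha=\prod_i\theta_i^{\alpha_i}$ are exactly $1,\omega,\ldots,\omega^{\Lambda^\mu-1}$. They are linearly independent over $\F_p$ because $m\geq\Lambda^\mu$.

Suppose that $s>\lambda+\beta$. Polynomials of degree less than $D$ interpolate arbitrary values on $s\leq D$ distinct points. Hence the matrix $(\chi_i(A_a(z)))_{a,i}$ has a nonzero $s\times s$ minor $\Delta$, on some column set $I$. Let $\xi$ be the list consisting of the coordinates of $z$, the values taken by $h$ on the points, and the coefficients $\theta_i$ with $i\notin I$. Its length is at most
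\[
\lambda+\beta+\mu-s\leq\mu-1 .
\]

The minor $\Delta$ is a polynomial in $\xi$ over $\F_p$ of degree at most $D(D-1)$. Every $\Delta\theta_i$ is a polynomial in $\xi$ over $\F_p$ of degree at most $D^2$. For $i\notin I$ this is immediate. For $i\in I$, apply Cramer's rule to
\[
\sum_{i\in I}\theta_i\chi_i(A_a(z))=h(A_a(z))-\sum_{i\notin I}\theta_i\chi_i(A_a(z)),\qquad 1\leq a\leq s,
\]
whose right-hand sides have degree at most $D$ in $\xi$.

Thus the $\Lambda^\mu$ elements $\Delta^{\mu\Lambda}\theta^\alpha$ lie in the $\F_p$-span of the monomials in $\xi$ of degree at most $D^2\mu\Lambda$. That span has dimension at most
\[
(2D^2\mu\Lambda)^{\mu-1}<\Lambda^\mu .
\]
Since $\Delta\neq0$, this contradicts the linear independence of the $\theta^\alpha$.
\end{proof}

\subsection{Degree Reduction}

The last construction is a variant of the replication and high-girth gadgets of \cite{Jia}. Fix $J,\gamma\geq3$ and an even integer $B\geq2$. A \emph{gadget} is a connected simple graph $\Gamma$ of girth at least $\gamma$ with $B$ distinguished vertices, called \emph{ports}. The ports have degree $J-1$ and pairwise distance at least $\gamma$. All other vertices have degree $J$. We write $|\Gamma|$ for the number of vertices.

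Given a $B$-left regular Tanner graph $\G$ with a sign attached to each node, form a matrix $H$ as follows. Replace each node $v$ by a copy of $\Gamma$. The vertices of the copy become columns, and each edge becomes a row with entries $+1$ and $-1$ at its endpoints. Keep one row for each old check. Match the $B$ ports with the $B$ checks of $v$, and give the corresponding entries the sign of $v$.

\begin{lemma}\label{lem:degree}
Arbitrarily large gadgets exist. The Tanner graph $\G'$ of $H$ is $J$-left regular, has girth at least $\gamma$, and satisfies the following statements.
\begin{enumerate}
\item[(i)] $s(\G')=|\Gamma|\,s(\G)$.
\item[(ii)] If every check of $\G$ has equally many positive and negative neighbors in a set $S$, then $H$ has a $0/1$ kernel vector over $\mathbb Z$ of weight $|\Gamma||S|$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $J$-regular graphs of arbitrarily large girth \cite{ES}. Taking components gives arbitrarily large connected $J$-regular graphs of girth greater than $\gamma$. In such a graph, the number of edges outside a spanning tree exceeds half the number of vertices. If the graph is large enough, we can choose $B/2$ of these edges at pairwise distance at least $\gamma$. Deleting them gives a gadget, with their endpoints as ports.

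Left regularity is immediate. A cycle of $\G'$ either stays in one copy of $\Gamma$ or crosses a copy between two different ports. In both cases its length is at least $2\gamma$.

The degree-two checks force a stopping set to contain each copy entirely or not at all. A union of copies gives each old check the same number of selected neighbors as the corresponding set in $\G$. This proves (i). For (ii), take the indicator vector of the copies belonging to $S$.
\end{proof}

\section{The Polynomial Tanner Graph}\label{sec:base}

This section constructs $\G_0$ from an instance $(G,k)$ of \textsc{Clique}, where $k\geq2$ and $G$ has $n$ vertices. It then describes all stopping sets of $\G_0$ in the no-case.

\subsection{Construction}

Set
\[
\kappa=\binom k2,\qquad \eta=\frac1{4\kappa},\qquad \pi_0=\Bigl(\frac{\eta}{32k^3}\Bigr)^k .
\]
For an integer $B$, put
\begin{gather*}
\rho=\frac1{16kB},\qquad
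M=\frac{k}{\pi_0}\Bigl\lceil\log_2\frac k\rho\Bigr\rceil,\qquad
r=\frac{8k^2M}{\eta},\\
Q=r+(4M)^k+\frac{kMr}{\eta}+2\kappa kM(4M)^k .
\end{gather*}
Let $B$ be the least positive multiple of $4\kappa k^2$ such that
\begin{equation}\label{eq:B}
\eta B\geq32k^4r^{2k}\qquad\text{and}\qquad \frac{B}{2k}\geq Q+M .
\end{equation}
For fixed $k$, both right-hand sides are polylogarithmic in $B$. Hence $B$ exists and is computable from $k$.

Take $p$ and $\X$ from Lemma~\ref{lem:rigid}. Assign to each $x\in\X$ a pair $1\leq i_x<j_x\leq k$, using each pair exactly $B/\kappa$ times. Let $q$ be any power of $p$ with $q^{kB}\geq n$. Put $\mathbb A=\F_q^B$, and let $\mathcal P$ be the space of polynomials of degree less than $k$ with coefficients in $\mathbb A$. Since $|\mathcal P|=q^{kB}$, we may identify $V(G)$ with a subset of $\mathcal P$.

The checks of $\G_0$ are the triples $(x,y,\sigma)\in\X\times\X\times\mathbb A^3$. We call $\sigma$ the \emph{label} of the check. There are two \emph{kinds} of nodes.
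\begin{itemize}
\item A \emph{test node} is a tuple $(x;\varphi,\varphi',\varphi'')$ with $x\in\X$, $\varphi\in\mathcal P$, and $\{\varphi',\varphi''\}\in E(G)$. For each $y\in\X$, its check \emph{at position $y$} is
\[
\bigl(x,y,(\varphi(y),\varphi'(y),\varphi''(y))\bigr).
\]
\item An \emph{evaluation node} is a tuple $(y;a_1,\ldots,a_k)$ with $y\in\X$ and $a_i\in\mathbb A$. For each $x\in\X$, its check \emph{at position $x$} is
\[
\Bigl(x,y,\bigl(\textstyle\sum_i a_ix^{i-1},\,a_{i_x},\,a_{j_x}\bigr)\Bigr).
\]
\end{itemize}
Test nodes have sign $+1$ and evaluation nodes have sign $-1$. The \emph{type} of a node consists of its kind and its first entry. Thus there are $2B$ types, and $\G_0$ is $B$-left regular.

Associate with each node $v$ a vector-valued polynomial $P_v$ of degree less than $k$. It is $(\varphi,\varphi',\varphi'')$ for a test node and $\sum_i a_iX^{i-1}$ for an evaluation node. A node is determined by its type and its polynomial, and its check at position $t$ records $P_v(t)$. We shall use three elementary properties.
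\begin{enumerate}
\item[(P1)] Each label of $v$ is a linear function of the coefficients of $P_v$. Conversely, these coefficients are a linear function of any $k$ labels of $v$, by interpolation. Both maps have coefficients in $\F_p$ and depend only on the type and the positions.
\item[(P2)] Distinct nodes $u,v$ of the same type share at most $k-1$ checks, and a shared check at position $t$ implies $P_u(t)=P_v(t)$. Nodes of opposite kinds share at most one check. Nodes of the same kind and different types share none.
\item[(P3)] If $C$ is a set of checks of $v$ covered by $Z$, then at least $|C|/k$ nodes of $Z\setminus\{v\}$ can be matched with distinct adjacent checks in $C$.
\end{enumerate}
For (P3), repeatedly choose a remaining check and a node covering it, and discard all checks that this node shares with $v$. By (P2), fewer than $k$ checks are discarded at each step.

\begin{lemma}[Completeness]\label{lem:complete}
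If $G$ has a $k$-clique, then $\G_0$ has a set $S$ with exactly one node of each type such that every check has equally many positive and negative neighbors in $S$.
\end{lemma}

\begin{proof}
Let $\psi_1,\ldots,\psi_k$ be a clique. For all $x,y\in\X$, select the nodes
\[
\Bigl(x;\sum_i x^{i-1}\psi_i,\ \psi_{i_x},\ \psi_{j_x}\Bigr)
\qquad\text{and}\qquad
\bigl(y;\psi_1(y),\ldots,\psi_k(y)\bigr).
\]
These two nodes have the same check with first coordinates $(x,y)$, and no other selected node has a check with those coordinates.
\end{proof}

\subsection{Few Nodes Are Captured}

A node is \emph{captured} by $Z$ if at least $(1-\eta)B$ of its checks are covered by $Z$. The next lemma is the only place where we use the absence of a clique.

\begin{lemma}\label{lem:capture}
Suppose that $G$ has no $k$-clique, and let $Z$ be a set of at most $MB$ nodes. Fix a type of test nodes. Among the nodes of this type and all evaluation nodes, at most $Q$ are captured by $Z$.
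\end{lemma}

\begin{proof}
Call a node \emph{self-covered} if at least $\eta B$ of its checks are covered by nodes of $Z$ of its own type. By (P2), a captured node that is not self-covered has at least $(1-2\eta)B\geq B/2$ checks covered by nodes of $Z$ of the opposite kind.

\medskip\noindent\textbf{Step 1: each type has fewer than $r$ self-covered nodes.}
Suppose that $U$ is a set of $r$ self-covered nodes of one type. Discard every position at which the polynomials of two members of $U$ agree. By \eqref{eq:B}, this discards at most $kr^2/2\leq\eta B/2$ positions.

By (P3), each $u\in U$ has at least $\eta B/(2k)$ partners $z\in Z$ of its own type, matched with distinct remaining positions $t$ satisfying $P_u(t)=P_z(t)$. Form a bipartite graph on disjoint copies of $U$ and $Z$ by joining $u$ to its partners, and label each edge by its position. Edges at the same vertex have different positions. At $u$ this holds by construction. At $z$ it holds because no two members of $U$ agree at a remaining position.

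The graph has at least $r\eta B/(2k)=4kMB$ edges. Vertices of $Z$ of degree less than $2k$ account for at most $2kMB$ of them. All degrees in $Z$ are at most $r$, so at least $2kMB/r=\eta B/(4k)$ vertices of $Z$ have degree at least $2k$. By the pigeonhole principle and \eqref{eq:B}, some set $U_0\subseteq U$ of size $2k$ has at least
\[
\frac{\eta B}{4kr^{2k}}\geq8k^3
\]
common neighbors.

Choose $2k$ of these neighbors greedily so that their $4k^2$ edges to $U_0$ have distinct positions. This is possible because fewer than $4k^2$ positions have been used before each choice, and each used position excludes at most $2k$ neighbors. Lemma~\ref{lem:rigid} now shows that all members of $U_0$ have the same polynomial, a contradiction.

\medskip\noindent\textbf{Step 2: an averaging argument.}
Let $U$ be a nonempty set of captured nodes of one kind, none of them self-covered. Consider ordered $k$-tuples of nodes of $Z$ of the opposite kind with pairwise distinct types. Each $u\in U$ shares a check with every member of at least $(B/2-k)^k\geq(B/4)^k$ such tuples. There are at most $(MB)^k$ tuples in all. Hence there are a tuple $(z_1,\ldots,z_k)$ and a set $U'\subseteq U$ with
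\begin{equation}\label{eq:average}
|U'|\geq\frac{|U|}{(4M)^k}
\end{equation}
such that every member of $U'$ shares a check with every $z_l$.

\medskip\noindent\textbf{Step 3: test nodes.}
Suppose that $U$ in Step 2 consists of test nodes of one type. That type and the nodes $z_1,\ldots,z_k$ specify $k$ checks of every member of $U'$. By (P1), $|U'|\leq1$, so $|U|\leq(4M)^k$. Together with Step 1, this bounds the number of captured nodes of the fixed type by $r+(4M)^k$.

\medskip\noindent\textbf{Step 4: evaluation nodes.}
By (P3), a type containing a self-covered node has at least $\eta B/k$ members in $Z$. There are at most $kM/\eta$ such types. By Step 1, at most $kMr/\eta$ evaluation nodes are self-covered.

Let $U$ be the set of all other captured evaluation nodes, and suppose that $|U|\geq2\kappa kM(4M)^k$. Step 2 gives test nodes $z_l=(x_l;\varphi_l,\varphi'_l,\varphi''_l)$ with distinct $x_l$, and a set $U'$ with $|U'|\geq2\kappa kM$. Solve the Vandermonde system
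\[
\sum_{i=1}^kx_l^{i-1}\psi_i=\varphi_l,\qquad1\leq l\leq k,
\]
for $\psi_1,\ldots,\psi_k\in\mathcal P$. Every $(y;a_1,\ldots,a_k)\in U'$ satisfies $\sum_ix_l^{i-1}a_i=\varphi_l(y)$ for all $l$. Therefore $a_i=\psi_i(y)$ for all $i$. In particular, different members of $U'$ have different values of $y$.

Fix a pair $i<j$. Exactly $B/\kappa$ positions $x$ are assigned this pair. A member of $U'$ has at most $2\eta B=B/(2\kappa)$ checks not covered by test nodes of $Z$. It thus shares checks with at least $B/(2\kappa)$ test nodes of $Z$ whose types are assigned $(i,j)$. By averaging, one such node $(x;\varphi,\varphi',\varphi'')$ shares checks with at least
\[
\frac{|U'|\,B/(2\kappa)}{MB}\geq k
\]
members of $U'$. Hence $\varphi'(y)=\psi_i(y)$ and $\varphi''(y)=\psi_j(y)$ for $k$ distinct values of $y$. It follows that
\[
\{\psi_i,\psi_j\}=\{\varphi',\varphi''\}\in E(G).
\]
This holds for every pair $i<j$, so $G$ has a $k$-clique, a contradiction.

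Thus $|U|<2\kappa kM(4M)^k$. Adding the bounds from Steps 3 and 4 gives $Q$.
\end{proof}

\subsection{Stopping Sets Have Few Degrees of Freedom}

A subset $S_0\subseteq S$ \emph{generates} $S$ if the nodes of $S$ can be ordered, with $S_0$ first, so that each node outside $S_0$ has at least $k$ checks covered by earlier nodes.

\begin{lemma}\label{lem:generate}
If $G$ has no $k$-clique, then every stopping set $S$ of $\G_0$ is generated by a subset of size at most $|S|/(8kB)$.
\end{lemma}

\begin{proof}
Call $v\in S$ \emph{primary} if it is a test node, or if it is an evaluation node with fewer than $k$ checks covered by test nodes of $S$. Every other node of $S$ has $k$ checks covered by primary nodes. It therefore suffices to generate the primary nodes.

\medskip\noindent\textbf{Phase I: disjoint second neighborhoods.}
Fix a primary node $v$. At least $B-k$ of its checks are covered by nodes of $S$ that are evaluation nodes or have the type of $v$. By (P3), at least $(B-k)/k\geq B/(2k)$ such nodes can be matched with distinct checks of $v$. Call them \emph{candidates}.

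We choose distinct candidates $u_1,\ldots,u_M$ and pairwise disjoint sets $W_1,\ldots,W_M\subseteq S$. Each $W_l$ will consist of $\eta B/k$ nodes, different from $u_l$, matched with distinct checks of $u_l$.

Suppose that the first $l-1$ choices have been made, and let $Z=W_1\cup\cdots\cup W_{l-1}$. Then $|Z|\leq MB$, so Lemma~\ref{lem:capture} shows that at most $Q$ candidates are captured by $Z$. By \eqref{eq:B}, some unused candidate $u_l$ is not captured. More than $\eta B$ of its checks are not covered by $Z$. Since $S$ is a stopping set, they are covered by $S\setminus Z$. Property (P3) supplies $W_l\subseteq S\setminus Z$.

\medskip\noindent\textbf{Phase II: sampling.}
Form $T\subseteq S$ by including each node independently with probability $\rho$. Say that $u_l$ is \emph{reached} if $|W_l\cap T|\geq k$. In that case $k$ checks of $u_l$ are covered by $T$.

Divide $W_l$ into $k$ blocks of size $B_0=\eta B/k^2$. Since $\rho B_0=\eta/(16k^3)\leq1$, each block meets $T$ with probability at least $\rho B_0/2$. Thus $u_l$ is reached with probability at least $\pi_0$. These $M$ events are independent because the sets $W_l$ are disjoint. Dividing the indices $l$ into $k$ equal groups gives
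\[
\Pr[\text{fewer than $k$ of $u_1,\ldots,u_M$ are reached}]
\leq k\,e^{-\pi_0M/k}\leq\rho .
\]

Make the choices of Phase I for every primary node before sampling. Let $S_0$ consist of $T$ and all primary nodes with fewer than $k$ reached candidates. The expected size of $S_0$ is at most $2\rho|S|=|S|/(8kB)$, so some outcome satisfies this bound.

To see that $S_0$ generates $S$, first add all nodes of $S$ with $k$ checks covered by $T$. These include all reached candidates. Then add the remaining primary nodes, and finally all other nodes.
\end{proof}

A generating set is nonempty. Hence in the no-case every stopping set has at least $8kB$ nodes, whereas a clique gives a codeword of weight $2B$. Together with Lemma~\ref{lem:degree}, this already proves \W-hardness of the exact problem. For an arbitrary gap we need the following consequence.

Put $\nu=3kB+1$ and encode each node $v$ by a point $[v]\in\F_q^\nu$. The first coordinate is an element of $\F_p$ naming its type, which is possible since $p>2B$. The other coordinates list the coefficients of $P_v$, padded with zeros. This encoding is injective.

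\begin{proposition}\label{prop:param}
Suppose that $G$ has no $k$-clique.
\begin{enumerate}
\item[(i)] For every stopping set $S$ of $\G_0$ of size $s$, there are an integer $\lambda\leq s/2-2B$, a vector $z\in\F_q^\lambda$, and affine maps $A_1,\ldots,A_s$ with coefficients in $\F_p$ such that
\[
\{[v]:v\in S\}=\{A_1(z),\ldots,A_s(z)\}.
\]
\item[(ii)] The number of stopping sets of size $s$ is at most $\bigl(4B(sB)^k\bigr)^s q^{s/2-2B}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $S_0$ from Lemma~\ref{lem:generate} and a corresponding order of $S$. Let $z$ list the padded coefficients of the nodes of $S_0$. Its length is $\lambda=3kB|S_0|\leq3s/8$. Since $s\geq8kB\geq16B$, we have $\lambda+2B\leq s/2$.

Record the type of each node in the order, and whether it belongs to $S_0$. For each node outside $S_0$, also record $k$ distinct positions and, for each position, the index of an earlier node covering that check. By (P1) and induction along the order, this record expresses every $[v]$ as an affine function of $z$ with coefficients in $\F_p$. This proves (i).

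For each node there are at most $2B(1+(sB)^k)\leq4B(sB)^k$ possible entries in the record. The record and $z$ determine $S$, which proves (ii).
\end{proof}

\section{Left Regular Minimum Distance Problem}\label{sec:left}

We now remove the small stopping sets described by Proposition~\ref{prop:param}. Let $h:\F_q^\nu\to\F_q$ be any map. A set of nodes is \emph{$h$-uniform} if $h([u])=h([v])$ whenever two of its members $u,v$ have the same type.

For each vector $c\in\F_q^{2B}$ indexed by the types, take a copy of $\G_0$. Retain in it only the nodes $v$ for which $h([v])$ equals the entry of $c$ at the type of $v$. Let $\G_h$ be the disjoint union of these $q^{2B}$ graphs. It is $B$-left regular, and its number of nodes is at most
\begin{equation}\label{eq:size}
q^{2B}\cdot2B\cdot q^{3kB}\leq q^{5kB}.
\end{equation}

Two observations relate $\G_h$ to $\G_0$. First, the set in Lemma~\ref{lem:complete} has one node of each type, so it survives in one of the copies for every $h$. Second, every nonempty intersection of a stopping set of $\G_h$ with one copy is an $h$-uniform stopping set of $\G_0$.

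\subsection{Intractability for Every Computable Factor}

The essential feature of the next theorem is that $w$ does not depend on $D$.

\begin{theorem}\label{thm:main}
Fix $J,\gamma\geq3$. There are computable functions $w(k)$ and $f(k,D)$ and a deterministic algorithm with the following behavior. Given an $n$-vertex graph $G$ and integers $k\geq2$ and $D\geq1$, it runs in time $f(k,D)n^{O(1)}$ and outputs a matrix $H$ with entries in $\{0,1,-1\}$. The Tanner graph $\G$ of $H$ is $J$-left regular, has girth at least $\gamma$, and satisfies the following statements.
\begin{enumerate}
\item[(i)] If $G$ has a $k$-clique, then $H$ has a $0/1$ kernel vector over $\mathbb Z$ of weight $w(k)$.
\item[(ii)] If $G$ has no $k$-clique, then $s(\G)>D$.
\end{enumerate}
\end{theorem}

\begin{proof}
Compute $B$, $p$, and $\X$ from $k$. Find a gadget $\Gamma$ for $(J,\gamma,B)$ by exhaustive search, and set
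\[
w(k)=2B|\Gamma| .
\]
Take $m_0$ from Lemma~\ref{lem:evasive} for $\nu=3kB+1$ and $D$. Let $q=p^m$, where $m$ is the least integer with $m\geq m_0$ and $p^{mkB}\geq n$. Construct $h$ by that lemma, and apply the degree reduction to $\G_h$ to obtain $H$.

The choice of $m$ gives $q^{kB}\leq p^{m_0kB}n$. Apart from computations depending only on $k$ and $D$, all objects are listed in time polynomial in $q^{kB}$, with an absolute exponent and a factor depending only on $k$ and $D$. This proves the time bound. Lemma~\ref{lem:degree} gives the degree and the girth.

Statement (i) follows from Lemma~\ref{lem:complete}, the first observation above, and Lemma~\ref{lem:degree}(ii).

For (ii), suppose that $G$ has no $k$-clique and $s(\G)\leq D$. By Lemma~\ref{lem:degree}(i) and the second observation, $\G_0$ has an $h$-uniform stopping set of size $s\leq D$. The map $h$ takes at most $2B$ values on its $s$ distinct points. Proposition~\ref{prop:param}(i) and Lemma~\ref{lem:evasive} give
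\[
s\leq\lambda+2B\leq s/2,
\]
a contradiction.
\end{proof}

\begin{corollary}\label{cor:main}
Fix $J,\gamma\geq3$. On Tanner graphs of girth at least $\gamma$, the following statements hold under deterministic FPT reductions.
\begin{enumerate}
\item[(i)] $\textsc{MinDistance}_J$ and $\textsc{MinStop}_J$ are \W-complete.
\item[(ii)] $\textsc{Gap}_{J,g}$ is \W-hard for every computable $g$ with $g(w)\geq w$.
\end{enumerate}
Unless $\mathrm{FPT}=\W$, neither the minimum distance nor the stopping distance has an FPT approximation within any computable function of $w$.
\end{corollary}

\begin{proof}
Compute $w=w(k)$ and apply Theorem~\ref{thm:main} with $D=g(w)$. Reducing the kernel vector modulo two proves (ii). Taking $g(w)=w$ gives the hardness in (i).

For membership in \W, we use the guess-and-check argument of \cite{Jia}. Build a nondeterministic machine whose alphabet contains the names of the nodes and checks, and whose transition table contains the graph. It guesses between one and $w$ distinct nodes and writes down their at most $Jw$ checks, with repetitions. It then verifies that every listed check occurs an even number of times, or at least twice, respectively. The number of steps is bounded by a computable function of $w$.
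\end{proof}

Taking $\gamma=6$ excludes $4$-cycles. The corollary therefore also applies to minimum even covers in linear $J$-uniform hypergraphs.

\subsection{Factors Growing With the Block Length}

A random coloring removes much larger stopping sets than the explicit one.

\begin{theorem}\label{thm:random}
Fix $J,\gamma\geq3$ and a computable function $\varepsilon:\mathbb N\to\mathbb Q_{>0}$ tending to zero. There is a randomized FPT reduction from \textsc{Clique} that outputs a parameter $w$ and a $J$-left regular Tanner graph $\G$ of girth at least $\gamma$, with $N$ nodes, such that the following statements hold.
\begin{enumerate}
\item[(i)] If $G$ has a $k$-clique, then $d(\G)\leq w$.
\item[(ii)] Otherwise, $s(\G)>wN^{\varepsilon(w)}$ with probability at least $2/3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Search for a gadget $\Gamma$ such that $w=2B|\Gamma|$ satisfies $\varepsilon(w)\leq1/(48k^2B)$. The search terminates because gadgets can be arbitrarily large. Let $q$ be the least power of $p$ satisfying
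\[
q^{kB}\geq n,\qquad q\geq\max\bigl\{|\Gamma|,\ (32B^{k+1})^4,\ (2B)^{8k}\bigr\}.
\]
Choose the values of $h$ independently, each from $\lceil\log_2q\rceil$ random bits, so that every element of $\F_q$ has probability at most $2/q$. Apply the degree reduction to $\G_h$. The running time and (i) follow as in Theorem~\ref{thm:main}.

Suppose that $G$ has no $k$-clique. A fixed set of $s$ nodes is $h$-uniform with probability at most $(2/q)^{s-2B}$. For $s\leq q^{1/(4k)}$, Proposition~\ref{prop:param}(ii) bounds the expected number of $h$-uniform stopping sets of size $s$ by
\[
\bigl(8B^{k+1}s^kq^{-1/2}\bigr)^s\leq\bigl(8B^{k+1}q^{-1/4}\bigr)^s\leq4^{-s}.
\]
These bounds sum to at most $1/3$. With probability at least $2/3$, we therefore have $s(\G)>|\Gamma|q^{1/(4k)}$. By \eqref{eq:size}, $N\leq q^{6kB}$, and so
\[
\frac{s(\G)}{w}>\frac{q^{1/(4k)}}{2B}\geq q^{1/(8k)}\geq N^{1/(48k^2B)}\geq N^{\varepsilon(w)}.\qedhere
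\]
\end{proof}

\subsection{Other Fields, Lattices, and Complexes}

Theorem~\ref{thm:main} transfers directly to several related problems. For simplicial complexes, \W-hardness was known for finding a small $2$-sphere \cite{BCKP} and for constant-factor approximation of the smallest cycle in a prescribed homology class \cite{BV}. In (iii) below, neither the shape nor the class of the cycle is prescribed.

\begin{corollary}\label{cor:other}
For every computable $g$ with $g(w)\geq w$, it is \W-hard under deterministic FPT reductions to distinguish optimum at most $w$ from optimum greater than $g(w)$ in each of the following problems.
\begin{enumerate}
\item[(i)] Find the least number of linearly dependent columns of a $\{0,1,-1\}$-matrix with three nonzero entries per column, over any fixed field.
\item[(ii)] Find the least value of $\sum_i|x_i|^a$ over the nonzero vectors of an integer lattice, for any fixed real $a\geq1$. This is the shortest vector problem in the $\ell_a$ norm.
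\item[(iii)] Find the least number of triangles in a nonzero mod-two $2$-cycle of a two-dimensional simplicial complex.
\end{enumerate}
\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:main} with $J=3$. Statement (i) follows from Proposition~\ref{prop:support}.

For (ii), take the integer kernel of $H$, a basis of which is computable in polynomial time. If it is zero, output a no-instance. Otherwise, observe that $\sum_i|x_i|^a$ is at least the support size of an integer vector, with equality for a $0/1$ vector.

For (iii), fix a triangulated sphere with three holes, each bounded by three edges, in which no interior edge joins two boundary vertices. Let $\tau$ be its number of triangles. Take disjoint $3$-cycles, one for each check. For each node, glue a copy of the surface to the cycles of its three checks. The result is a simplicial complex. The interior edges force a $2$-cycle to contain each copy entirely or not at all, and the boundary edges impose the parity checks. The optimum is therefore $\tau d(\G)$. Use the parameter $\tau w(k)$ and $D=g(\tau w(k))$.
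\end{proof}

\section{Discussion}\label{sec:discussion}

The degree hypotheses cannot be relaxed. For $J\leq2$, the minimum distance is computable in polynomial time. If the check degrees are at most $K$, one can start from a node and repeatedly branch over the neighbors of an unsatisfied check. This finds a codeword of weight at most $w$, if one exists, in time $K^wN^{O(1)}$; see \cite{DKP} for algorithms of this kind. Thus the $(J,K)$-regular problem with fixed $K$, shown NP-complete in \cite{Jia}, is fixed-parameter tractable. Our instances necessarily have unbounded check degrees. Corollary~\ref{cor:main} shows that large girth cannot substitute for a bound on those degrees.

Two quantitative questions remain. The parameter $w(k)$ in our reduction is exponential in a power of $k$, so the proof does not identify the best exponent of $N$ for an exact algorithm. Also, the exponent of the gap in Theorem~\ref{thm:random} tends to zero as $w$ grows. This is inherent in the construction, because $\G_0$ has only $B^2q^{3B}$ checks while it has at least $q^{kB}$ nodes. We expect that a fixed exponent is nevertheless possible.

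\begin{conj}
There is a constant $c>0$ for which it is \W-hard, under randomized reductions, to distinguish $d(\G)\leq w$ from $d(\G)>wN^c$ on $3$-left regular Tanner graphs.
\end{conj}

\section{Conclusion}\label{sec:conclusion}

For every fixed left degree $J\geq3$ and every fixed lower bound on the girth, we have proved the following results.
\begin{itemize}
\item[(i)] The minimum distance and stopping distance problems are \W-complete.
\item[(ii)] Both are \W-hard to approximate within any computable function of the parameter, under deterministic reductions.
\item[(iii)] Under randomized reductions, both remain hard within $N^{\varepsilon(w)}$ for every computable $\varepsilon(w)\to0$.
\end{itemize}
All three rest on Lemma~\ref{lem:generate}: in the absence of a clique, every stopping set of the polynomial Tanner graph is generated by a small fraction of its nodes. Since that lemma has no restriction on the size of the stopping set, a coloring can raise the stopping distance arbitrarily without changing the weight of the intended codeword.

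\end{document}
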